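# A single plane wave determines a sound-soft obstacle for almost every incident direction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sound-soft obstacle in $\mathbb R^n$, $n\ge2$, is determined among all sound-soft obstacles by the far-field pattern of one plane wave, at any fixed wavenumber and for almost every incident direction. Nothing is assumed about the size, shape or number of components of the obstacles, and screens are allowed. The exceptional directions form a pluripolar set, which has Hausdorff dimension zero when $n=2$. As an application, one realization of the data generated by a distant small random scatterer almost surely determines the obstacle within any compact class. The proof combines analytic continuation in the incident direction with a minimum principle on complex nodal curves.

## 1. Introduction

Radar, sonar and seismic exploration all seek the shape of an object from the waves that it scatters, and the first mathematical question is how much data this requires. For a sound-soft obstacle $D\subset\mathbb R^n$ and a fixed wavenumber $k$, Schiffer's argument shows that the far-field patterns $u_D^\infty(\cdot,d)$ of infinitely many plane waves $e^{ikx\cdot d}$ suffice [10, 18]. A single pattern already depends on $n-1$ variables, as does $\partial D$. Whether it determines $D$ is known as Schiffer's problem; see [9] for its history.

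Uniqueness from one wave has been established under a priori assumptions. The obstacles may be small compared with the wavelength [11, 15], or close to each other [26]. They may be balls [21], polyhedra [2, 7], or have nowhere analytic boundaries [16]. Boundaries with high curvature are studied in [5]. (Unconditional uniqueness is asserted in the preprint [22], but later work continues to treat the problem as open [23, 24], and we do not use that claim.)

The result closest to ours is due to H. Liu [23], who observed that a random plane wave almost surely distinguishes two *fixed* obstacles. The recent single-measurement theorem of [20] also concerns a fixed pair. Such statements do not imply that the data determine the obstacle, because the second obstacle may depend on the direction that was drawn, and there are uncountably many candidates.

Random directions arise naturally in passive imaging. Garnier, Haddar and Montanelli [13] illuminate $D$ by way of a small scatterer at a random, distant position. Near $D$, each realization acts asymptotically as a plane wave with a random direction. They apply the linear sampling method to correlations accumulated over $L$ realizations. For $L=1$ the correlation has rank one, and the question whether it still determines $D$ leads to Schiffer's problem with a random direction.

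We solve that problem. For every obstacle $D$ and every $k>0$, there is a set $P\subset\mathbb S^{n-1}$ of measure zero such that, for all $d\notin P$ and **all** obstacles $D'$,
$$u^\infty_{D'}(\cdot,d)=u^\infty_D(\cdot,d)\quad\Longrightarrow\quad D'=D .$$
The precise statement is Theorem 5.2. It also yields deterministic results. A ball is determined among all obstacles by any one plane wave, and a solid of revolution is determined among all solid obstacles by any one plane wave that is not parallel to its axis.

The difficulty is that $\partial D'$ could be a nodal hypersurface of the analytically continued total field that moves with $d$. Moving nodal hypersurfaces do occur for reflection by a half-space, so they cannot be excluded by a local argument. After describing the model (section 2), we show that almost all directions share one domain of analytic continuation (section 3). We then prove that a moving nodal hypersurface would continue to infinity through complex directions, where the radiation condition forbids it (section 4). Uniqueness follows in section 5, and section 6 returns to the model of [13].

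## 2. Scattering model

Fix $n\ge2$ and $k>0$. A *solution* always means a solution of $\Delta v+k^2v=0$. We write $B(x,\rho)$ for an open ball, $B_R=B(0,R)$, and $\mathbb C^*=\mathbb C\setminus\{0\}$. On $\mathbb C^n$, the product $x\cdot d$ is bilinear and $|d|$ is the Hermitian norm.

An *obstacle* is a compact set $D\subset\mathbb R^n$ whose complement $\Omega$ is connected and regular for the Dirichlet problem, that is, Wiener's criterion holds at each point of $\partial\Omega$. The regularity condition is met by closures of Lipschitz open sets, by Lipschitz screens, and by finite unions of nondegenerate planar continua. An obstacle is *solid* if it is the closure of its interior.

Given an incident field $u^i$ that is a solution near $D$, the scattered field $u^s$ and the total field $u=u^i+u^s$ satisfy
$$\begin{cases}\Delta u^s+k^2u^s=0&\text{in }\Omega,\\ u=0&\text{on }\partial\Omega,\\ u^s\text{ is radiating}.\end{cases}\tag{2.1}$$
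The boundary condition means that $\chi u\in H^1_0(\Omega)$ for a cutoff $\chi$ equal to one near $D$. The variational formulation of (2.1) on $\Omega\cap B_R$, with the Dirichlet-to-Neumann map on $\partial B_R$, is well posed [6]. We set $u=0$ on $D$. By Wiener regularity, $u$ is then continuous across $\partial\Omega$ [14, sect. 8.10].

We denote by $u(\cdot,d)$ the total field for $u^i=e^{ikx\cdot d}$. We denote by $G_D(\cdot,y)$ the total field for the point source
$$\phi(x,y)=\Phi(|x-y|),\qquad \Phi(s)=\frac i4\Big(\frac{k}{2\pi s}\Big)^{n/2-1}H^{(1)}_{n/2-1}(ks).$$
For a bounded open set $V$, let $\mathcal H(V)$ be the space of solutions in $V$ that tend to zero at $\partial V$. The next lemma collects classical facts, the last two of which underlie [11, 26].

**Lemma 2.1 (Classical facts).**

(a) *For each $x\in\Omega$ there is $d\in\mathbb S^{n-1}$ with $u(x,d)\ne0$.*

(b) *The fields $u(\cdot,d)$, $d\in\mathbb S^{n-1}$, are linearly independent on $\Omega$.*

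(c) *The space $\mathcal H(V)$ is finite-dimensional. It is trivial if the measure $|V|$ is less than a positive constant depending only on $n$ and $k$.*

*Proof.* (a) By Green's formula, $u(x,d)$ is a nonzero constant times the far-field pattern of $G_D(\cdot,x)$ in the direction $-d$. There are no terms on $\partial\Omega$, since both fields lie in $H_0^1$ near $D$. If this pattern vanished identically, Rellich's lemma and analyticity would give $G_D(\cdot,x)=0$ in $\Omega\setminus\{x\}$. But $G_D(\cdot,x)$ is singular at $x$.

(b) If $\sum_j\alpha_ju(\cdot,d_j)=0$, then $\sum_j\alpha_je^{ikx\cdot d_j}\to0$ at infinity. Averaging against $e^{-ikx\cdot d_j}$ over large balls gives $\alpha_j=0$.

(c) It suffices to consider real $v\in\mathcal H(V)$. For $\delta>0$, the function $v_\delta=\operatorname{sgn}(v)(|v|-\delta)_+$ is Lipschitz with compact support in $V$, and
$$\int_V|\nabla v_\delta|^2=k^2\int_V vv_\delta\le k^2\int_Vv^2 .$$
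Hence $v\in H_0^1(V)$ and $\|\nabla v\|_2\le k\|v\|_2$. The claims follow from the compactness of $H_0^1(V)\subset L^2(V)$ and from Poincaré's inequality $\|v\|_2\le C|V|^{1/n}\|\nabla v\|_2$. ∎

We shall let $d$ vary in a *subsphere*
$$\Sigma=\{c+\kappa\xi:\ \xi\in E,\ |\xi|=1\}\subset\mathbb S^{n-1}.$$
Here $E\subset\mathbb R^n$ is a subspace of dimension $m+1\ge2$, $c\perp E$, and $\kappa=(1-|c|^2)^{1/2}>0$. The main example is $\Sigma=\mathbb S^{n-1}$. The complexification
$$Q=\{c+\kappa\xi:\ \xi\in E+iE,\ \xi\cdot\xi=1\}$$
is a connected complex manifold. For $d\in Q$ we have $d\cdot d=1$ and $|d|\ge1$, so $e^{ikx\cdot d}$ is a solution and $u(\cdot,d)$ is defined.

A subset of $Q$ is *pluripolar* if it is locally contained in the $-\infty$ set of a plurisubharmonic function that is not identically $-\infty$. We use three facts, in which the constant $-\infty$ counts as plurisubharmonic.

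* **(F1)** Countable unions of pluripolar sets are pluripolar, and so are zero sets of nonzero holomorphic functions on connected open sets [17]. A pluripolar subset of $\Sigma$ has zero $m$-dimensional measure [25]. If $m=1$, it has zero logarithmic capacity, and hence Hausdorff dimension zero.

* **(F2)** Let $h_\ell$ be plurisubharmonic on $Q$ and locally uniformly bounded above, and let $h=\limsup_\ell h_\ell$. Its upper semicontinuous regularization $h^*$ is plurisubharmonic, and $\{h<h^*\}$ is pluripolar [3, 17]. If $h\le\alpha$ everywhere and $\alpha'>\alpha$, then on each compact set $h_\ell\le\alpha'$ for all large $\ell$ (Hartogs' lemma [17]).

* **(F3)** A plurisubharmonic function on $Q$ that is bounded above is constant.

To see (F3), apply Liouville's theorem along the entire curves $t\mapsto c+\kappa e^{tS}\xi$, where $S$ is complex and skew-symmetric on $E+iE$. These exponentials generate $SO(m+1,\mathbb C)$, which acts transitively on $Q$.

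A *family* on an open set $V\subset\mathbb R^n$ is a continuous function $F(x,d)$ on $V\times Q$ that is a solution in $x$ and holomorphic in $d$. By Lemma A.1, $u$ is a family on $\Omega$, and every family is real-analytic on $V\times\Sigma$. The obstacle $D$ and the subsphere $\Sigma$ are fixed from now on.

## 3. Analytic continuation of the total field

A second obstacle with the same data may be smaller than $D$, in which case $u(\cdot,d)$ continues into $D$ for that particular $d$. We show that, outside a pluripolar set of directions, the whole family then continues. The local step adapts the classical argument of Hartogs and Lelong for power series with holomorphic coefficients [19].

**Lemma 3.1 (Radius of continuation).** *Let $F$ be a family on $B(x_0,\rho_0)$. There is a pluripolar set $P_F\subset Q$ with the following property. If $\rho>\rho_0$ and $F(\cdot,d)$ extends to a solution in $B(x_0,\rho)$ for one $d\in Q\setminus P_F$, then $F$ extends to a family on $B(x_0,\rho)$.*

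*Proof.* Take $x_0=0$. Let $j_\ell(r)$ be the multiple of $r^{1-n/2}J_{\ell+n/2-1}(kr)$ with leading term $r^\ell$. The power series of the Bessel function gives $j_\ell(r)=r^\ell(1+O(1/\ell))$, uniformly for bounded $r$. Expand
$$F(r\omega,d)=\sum_{\ell\ge0}j_\ell(r)Y_\ell(\omega,d),\tag{3.1}$$
where $Y_\ell(\cdot,d)$ is a spherical harmonic of degree $\ell$ that depends holomorphically on $d$. With norms in $L^2(\mathbb S^{n-1})$, Bessel's inequality gives
$$\|Y_\ell(\cdot,d)\|\le2r^{-\ell}\|F(r\,\cdot,d)\|\qquad(r<\rho_0,\ \ell\ge\ell_0(r)).\tag{3.2}$$
The plurisubharmonic functions $h_\ell(d)=\ell^{-1}\log\|Y_\ell(\cdot,d)\|$ are therefore locally uniformly bounded above, and $h=\limsup h_\ell\le-\log\rho_0$. By (F2) and (F3), $h^*$ is constant and $P_F=\{h<h^*\}$ is pluripolar.

Suppose that $F(\cdot,d)$ extends to $B(0,\rho)$ for some $d\notin P_F$. For this $d$, (3.2) holds for every $r<\rho$, so $h^*=h(d)\le-\log\rho$. Thus $h\le-\log\rho$ on all of $Q$. Hartogs' lemma and the bound $\|Y_\ell\|_\infty\le C(1+\ell)^{n/2}\|Y_\ell\|$ show that (3.1) converges locally uniformly on $B(0,\rho)\times Q$. Its sum is the required family. ∎

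Give the set of germs of families its usual topology, in which the germs of any one family form an open set. This space is Hausdorff because solutions are analytic. Let $X$ be the connected component that contains the germs of $u$ at the points of $\Omega$. It comes with three maps:

* the projection $\Pi:X\to\mathbb R^n$, which is a local homeomorphism;
* the section $\sigma_0:\Omega\to X$, which sends $x$ to the germ of $u$ at $x$;
* the evaluation $U:X\times Q\to\mathbb C$, which satisfies $U(\sigma_0(x),d)=u(x,d)$.

By the Poincaré–Volterra theorem, $X$ is second countable. We use $\Pi$ to give local coordinates on $X$.

**Theorem 3.2 (Simultaneous continuation).** *There is a pluripolar set $P_1\subset Q$ such that the following holds for $d\in Q\setminus P_1$. Let $D\subset B_R$, let $\Omega'$ be a connected open set containing $\{|x|>R\}$, and let $v$ be a solution in $\Omega'$ that equals $u(\cdot,d)$ for $|x|>R$. Then there is a continuous map $\sigma:\Omega'\to X$, equal to $\sigma_0$ for $|x|>R$, such that*
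$$\Pi(\sigma(x))=x\quad\text{and}\quad U(\sigma(x),d)=v(x)\qquad(x\in\Omega').$$

*Proof.* Represent each $a\in X$ by a family $F_a$ on a ball centered at $\Pi(a)$, and let $\iota_d(a)$ be the germ of $F_a(\cdot,d)$ at $\Pi(a)$. Then $\iota_d$ is a local homeomorphism from $X$ to the space of germs of solutions.

The set $X_{\mathbb Q}=\Pi^{-1}(\mathbb Q^n)$ is countable and dense. Let $P_1$ be the union of the sets $P_{F_a}$, $a\in X_{\mathbb Q}$, and of the sets
$$\{d:\iota_d(a)=\iota_d(b)\},\qquad a\ne b\text{ in }X_{\mathbb Q},\quad \Pi(a)=\Pi(b).$$
Each set of the second kind lies in the zero set of $(F_a-F_b)(x,\cdot)$, which is a nonzero holomorphic function for a suitable $x$. Hence $P_1$ is pluripolar. Fix $d\notin P_1$.

The map $\iota_d$ is injective. Indeed, if it identified two distinct points, it would also identify two distinct nearby points lying over a rational point.

Its image is closed. To see this, let $w$ be a solution in $B(x,3\rho)$ whose germ at $x$ is in the closure of the image. There is $a\in X_{\mathbb Q}$, with $x'=\Pi(a)\in B(x,\rho)$, such that $\iota_d(a)$ is the germ of $w$ at $x'$. By Lemma 3.1, the germ $a$ is represented by a family on $B(x',2\rho)$. The germ of that family at $x$ belongs to $X$, and $\iota_d$ sends it to the germ of $w$ at $x$.

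Thus $\iota_d$ is a homeomorphism onto a connected component of the space of germs. This component contains the germs of $v$ near infinity, and therefore all germs of $v$. Define $\sigma(x)$ as the preimage of the germ of $v$ at $x$. ∎

For $d\notin P_1$, the exterior of every obstacle with the same data therefore embeds in one manifold $X$, which does not depend on $d$.

## 4. Nodal sets of the total field

For $d\in\Sigma$, define the nodal set and its fixed part by
$$Z_d=\{a\in X:U(a,d)=0\},\qquad N=\bigcap_{d\in\Sigma}Z_d .$$
Our aim is to show that $Z_d\setminus N$ has codimension at least two for almost every $d$.

Fix orthonormal vectors $e_1,e_2\in E$, and set
$$d(\zeta)=c+\frac\kappa2\big[\zeta(e_1-ie_2)+\zeta^{-1}(e_1+ie_2)\big]\in Q,\qquad\zeta\in\mathbb C^* .$$
For $|\zeta|=1$ this describes a great circle of $\Sigma$. We have
$$\overline{d(\zeta)}=d(1/\bar\zeta),\qquad |d(\zeta)|^2=|c|^2+\frac{\kappa^2}{2}\big(|\zeta|^2+|\zeta|^{-2}\big).\tag{4.1}$$
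We study the set
$$A=\big\{a\in X:\ U(a,d(\zeta))=U(a,\overline{d(\zeta)})=0\text{ for some }\zeta\in\mathbb C^*\big\}.$$
It is $\sigma$-compact, hence measurable, and it contains $Z_d$ for every $d$ on the great circle.

**Lemma 4.1 (No nodal curves at infinity).** *Let $\omega\in\mathbb S^{n-1}$ satisfy $\omega\cdot(e_1-ie_2)\ne0$. There is $r_1>0$ such that $\sigma_0(r\omega)\in A$ for at most countably many $r>r_1$.*

*Proof.* By Lemma A.1, the functions
$$f(r,\zeta)=u(r\omega,d(\zeta)),\qquad g(r,\zeta)=\overline{f(\bar r,1/\bar\zeta)}$$
are holomorphic on $\{\operatorname{Re}r>r_0\}\times\mathbb C^*$, and they are not identically zero. For real $r$, the point $\sigma_0(r\omega)$ lies in $A$ exactly when $f(r,\cdot)$ and $g(r,\cdot)$ have a common zero. Let $W$ be the union of the nonvertical curves in $\{f=g=0\}$, as defined in Appendix B. It suffices to show that $W$ has no point with $\operatorname{Re}r>r_1$ when $r_1$ is large.

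Write $d=d(\zeta)$ and $\psi(r,\zeta)=r(\omega\cdot d-1)$. If $f(r,\zeta)=0$, then $e^{ikr\omega\cdot d}=-u^s(r\omega,d)$, and (A.1) gives
$$e^{-k\operatorname{Im}\psi}\le|r|^{-1/2}e^{C|d|}.$$
If $g(r,\zeta)=0$, the same inequality holds at $(\bar r,\bar d)$, where $\psi$ is replaced by $\bar\psi$. Therefore
$$k|\operatorname{Im}\psi|+\tfrac12\log|r|\le C|d|\qquad\text{on }W.\tag{4.2}$$

Let $r_1>\max(r_0,1)$ and $W_1=W\cap\{\operatorname{Re}r\ge r_1\}$. By (4.2), $|d|\ge(\log r_1)/(2C)$ on $W_1$. Moreover,
$$\omega\cdot d=\omega\cdot c+\beta\zeta+\bar\beta\zeta^{-1},\qquad\beta=\tfrac\kappa2\,\omega\cdot(e_1-ie_2)\ne0 .$$
By (4.1), there is $\gamma>0$ such that $|\omega\cdot d-1|\ge\gamma|d|$ whenever $|d|$ is large. Using (4.2) again, we obtain, for large enough $r_1$,
$$\operatorname{Re}(\psi^2)=|\psi|^2-2(\operatorname{Im}\psi)^2\ge\Big(\gamma^2|r|^2-\frac{2C^2}{k^2}\Big)|d|^2\ge\frac{\gamma^2}2|r|^2|d|^2\qquad\text{on }W_1.\tag{4.3}$$

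Suppose that $W_1$ has a point with $\operatorname{Re}r>r_1$. Choose $M>0$ so large that
$$H(r,\zeta)=\operatorname{Re}\big(\psi^2-M(r-r_1)\big)$$
is negative at that point. By (4.3), $|r||d|^2\le2M/\gamma^2$ on $W_1\cap\{H\le0\}$, so this set is compact by (4.1). Hence $H$ attains a negative minimum on $W_1$.

Among the minimizers, take one with the largest $\operatorname{Re}r$, say $(r_*,\zeta_*)$. Since $H>0$ on $W_1\cap\{\operatorname{Re}r=r_1\}$, we have $\operatorname{Re}r_*>r_1$. Along a branch $s\mapsto(r_*+s^\nu,\zeta(s))$ of $W$ through this point, $H$ is harmonic in $s$ and has a minimum at $s=0$. It is therefore constant. The branch then contains minimizers with larger $\operatorname{Re}r$, a contradiction. ∎

Estimate (4.2) expresses that an outgoing wave is too weak to cancel a plane wave far away, unless the complex direction is large and the phase difference $\psi$ is nearly real. The minimum principle shows that no complex curve can remain in that region. We next carry this information from infinity to all of $X$.

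**Lemma 4.2 (Propagation from infinity).** *The set $A$ has empty interior.*

*Proof.* Let $O\subset X$ be an open set that $\Pi$ maps homeomorphically onto a ball, and identify it with that ball. We claim that $A$ meets each chord $\{x_0+t\omega:t\in I\}$ of $O$ either in a countable set or in a set of full length.

By Lemma A.1, $f(t,\zeta)=U(x_0+t\omega,d(\zeta))$ extends holomorphically to $T\times\mathbb C^*$, where $T$ is a union of disks centered at the points of $I$. If $f\equiv0$, the chord lies in $A$. Otherwise, let $g(t,\zeta)=\overline{f(\bar t,1/\bar\zeta)}$ and define $W$ as in Appendix B. If $W$ is empty, the intersection is countable. If not, it has full length by Lemma B.1. This proves the claim.

Let $X'$ be the open set of points having a neighborhood in which $A$ has full measure. Suppose that $O$ contains a point $x_0\in X'$. Using polar coordinates about $x_0$, we see that almost every chord through $x_0$ meets $A$ in a set of positive length, and hence of full length. Thus $O\subset X'$, which shows that $X'$ is also closed.

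If $A$ had an interior point, we would conclude that $X'=X$. For almost every $\omega$, we would then have $\sigma_0(r\omega)\in A$ for almost every large $r$. This contradicts Lemma 4.1. ∎

**Theorem 4.3 (Nodal hypersurfaces do not move).** *There is a pluripolar set $P_2\subset\Sigma$ such that, for $d\in\Sigma\setminus P_2$, the set $Z_d\setminus N$ is a countable union of submanifolds of dimension at most $n-2$.*

*Proof.* The real-analytic set
$$\{(a,d)\in(X\setminus N)\times\Sigma:\ U(a,d)=0\}$$
is a countable union of connected real-analytic submanifolds $\mathcal M$ [4]. We may assume that the projections to $X$ and to $\Sigma$ have constant rank on each $\mathcal M$. Indeed, the set where a rank is not maximal is a proper analytic subset of $\mathcal M$, which can be decomposed in turn.

We claim that $\dim\mathcal M\le n+m-2$. For $a\notin N$, the function $U(a,\cdot)$ is real-analytic and not identically zero on $\Sigma$. Hence the fibers of $\mathcal M\to X$ have dimension at most $m-1$. If the claim fails, then $\mathcal M$ is a hypersurface and these fibers have dimension $m-1$. At a point $(a,d)\in\mathcal M$, there is then $\tau\in T_d\Sigma$ such that $(0,\tau)$ is not tangent to $\mathcal M$.

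Take the great circle of $\Sigma$ through $d$ tangent to $\tau$. By the implicit function theorem, for each $a'$ near $a$ there is $d'$ on this circle with $(a',d')\in\mathcal M$. The set $A$ associated with the circle thus contains a neighborhood of $a$. This contradicts Lemma 4.2 and proves the claim.

If $\mathcal M\to\Sigma$ has rank $m$, its fibers have dimension at most $n-2$. If its rank is smaller, its image is a countable union of real-analytic submanifolds of $\Sigma$ of dimension less than $m$. Each of these lies locally in the zero set of a nonzero holomorphic function, so the image is pluripolar. Let $P_2$ be the union of these images. ∎

## 5. Uniqueness from a single plane wave

Theorem 4.3 leaves the fixed set $N$ as the only possible source of ambiguity. The components of its complement are countable in number, so Schiffer's eigenfunction argument can be applied to each of them.

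Call $d\in\Sigma$ *resonant* if there is a component $Y$ of $X\setminus N$ such that $\Pi|_Y$ is injective, $\Pi(Y)$ is bounded, and $U(\cdot,d)\circ(\Pi|_Y)^{-1}\in\mathcal H(\Pi(Y))$.

**Lemma 5.1 (Resonant directions).** *The set $P_3$ of resonant directions is countable.*

*Proof.* A linear relation among the functions $U(\cdot,d)$ on a component $Y$ would extend to $X$, and hence to $\sigma_0(\Omega)$. By Lemma 2.1(b) and (c), each $Y$ therefore accounts for finitely many resonant directions. There are countably many components because $X$ is second countable. ∎

The three exceptional sets together give the main theorem.

**Theorem 5.2 (Uniqueness for almost every direction).** *Let $n\ge2$ and $k>0$, let $D\subset\mathbb R^n$ be an obstacle, and let $\Sigma\subset\mathbb S^{n-1}$ be a subsphere. There is a pluripolar set $P\subset\Sigma$ with the following property. If $d\in\Sigma\setminus P$ and $D'$ is any obstacle such that*
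$$u^\infty_{D'}(\cdot,d)=u^\infty_D(\cdot,d),$$
*then $D'$ and $D$ have the same interior. If $\Sigma=\mathbb S^{n-1}$, or if both obstacles are solid, then $D'=D$.*

*The set $P$ has measure zero in $\Sigma$. If $\Sigma$ is a circle, $P$ has zero logarithmic capacity and Hausdorff dimension zero.*

*Proof.* Let $P=(P_1\cap\Sigma)\cup P_2\cup P_3$. The statements about its size follow from (F1). Fix $d\in\Sigma\setminus P$.

Let $Y$ be a component of $X\setminus N$. By Theorem 4.3, the relatively closed set $Y\cap Z_d$ has zero $(n-1)$-dimensional Hausdorff measure. Hence $Y\setminus Z_d$ is connected and dense in $Y$. The components of $X\setminus Z_d$ are thus exactly the sets $Y\setminus Z_d$. Since $|u(x,d)|\to1$ at infinity, one of them contains $\sigma_0(x)$ for all large $|x|$. Call it $X_d^\infty$.

Let $v$ be the total field of $D'$ for the direction $d$, and let $\Omega'=\mathbb R^n\setminus D'$. Recall that $v$ is continuous on $\mathbb R^n$ and vanishes on $D'$. By Rellich's lemma, $v=u(\cdot,d)$ outside a ball, so Theorem 3.2 provides a section $\sigma:\Omega'\to X$.

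*Step 1: if $V$ is a component of $\{v\ne0\}$, then $\sigma(V)$ is a component of $X\setminus Z_d$.* The set $\sigma(V)$ is open, connected and disjoint from $Z_d$. Suppose that $x_j\in V$ and $\sigma(x_j)\to a\notin Z_d$. Then $x_j\to x=\Pi(a)$, and $v(x)=U(a,d)\ne0$ by continuity. Hence $x\in V$ and $a=\sigma(x)$. So $\sigma(V)$ is also closed in $X\setminus Z_d$.

*Step 2: no component $V$ is bounded.* Write $\sigma(V)=Y\setminus Z_d$. The local homeomorphism $\Pi$ is injective on this dense open subset of $Y$, and therefore on $Y$. Indeed, if two disjoint open subsets of $Y$ were mapped homeomorphically onto the same ball, the images of their parts in $Y\setminus Z_d$ would be dense and open in that ball, and would meet.

By density, $V\subset\Pi(Y)\subset\overline V$ and $U(\cdot,d)=v\circ\Pi$ on $Y$. The boundary of $\Pi(Y)$ lies in $\partial V$, where $v=0$. If $V$ were bounded, $d$ would be resonant, which we have excluded.

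*Step 3: the interiors agree.* Since $|v|\to1$ at infinity, $\{v\ne0\}$ has exactly one unbounded component. Steps 1 and 2 apply both to $D'$ and to $D$, and give
$$V:=\{v\ne0\}=\Pi(X_d^\infty)=\{u(\cdot,d)\ne0\},\qquad\sigma=\sigma_0\text{ on }V.\tag{5.1}$$
By analyticity, $V$ is dense in $\Omega'$ and in $\Omega$. Both obstacles therefore have the interior $\mathbb R^n\setminus\overline V$. If they are solid, they coincide.

*Step 4: the case $\Sigma=\mathbb S^{n-1}$.* By Lemma 2.1(a), $\sigma_0(\Omega)$ does not meet $N$. Theorem 4.3 then shows that $\Omega\setminus V$ is a countable union of submanifolds of dimension at most $n-2$, so it has zero capacity in $\mathbb R^n$. It contains $D'\cap\Omega$. Any point of $D'\cap\Omega$ would thus be an irregular boundary point of $\Omega'$. Hence $D'\subset D$.

Now let $d'\in\mathbb S^{n-1}$ be arbitrary. The continuous functions $u(\cdot,d')$ and $U(\sigma(\cdot),d')$ agree on $V$, and hence on $\Omega'$. In particular, $u(\cdot,d')$ is a solution in $\Omega'$. Since $H_0^1(\Omega)\subset H_0^1(\Omega')$, it is the total field of $D'$ for the direction $d'$. All plane-wave total fields of $D'$ therefore vanish on $D\setminus D'$. By Lemma 2.1(a) applied to $D'$, this set is empty. ∎

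Formula (5.1) describes the obstacle directly. Continue the measured total field analytically from infinity along all paths on which it does not vanish. The points reached form a dense subset of the exterior of $D$, and none of them lies in $D$. Since far-field patterns are analytic, it is enough to know the data on an open set of observation directions.

Symmetry turns Theorem 5.2 into statements about prescribed directions.

**Corollary 5.3 (Prescribed directions).** *Let $k>0$ and $d\in\mathbb S^{n-1}$ be arbitrary.*

(a) *A ball is determined among all obstacles by its far-field pattern for the direction $d$.*

(b) *A solid obstacle of revolution in $\mathbb R^3$ is determined among all solid obstacles by that pattern, unless $d$ is parallel to its axis.*

(c) *For any obstacle $D$ and almost every rotation $\mathcal R\in SO(n)$, the obstacle $\mathcal RD$ is determined among all obstacles by that pattern.*

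*Proof.* Equality of far-field patterns is preserved when both obstacles are translated, and when both obstacles and the direction are rotated. If (a) failed for one direction, it would fail for all of them. If (b) failed for $d$, it would fail on the whole circle $\Sigma$ obtained by rotating $d$ about the axis. Both conclusions contradict Theorem 5.2. For (c), note that $\mathcal R^{-1}d$ is uniformly distributed on $\mathbb S^{n-1}$. ∎

## 6. Data generated by one small random scatterer

In the asymptotic model of [13], a small scatterer at $y_\epsilon$ produces the signal
$$\tilde v_\epsilon(x)=\mu_\epsilon\,G_D(x,y_\epsilon),\qquad\mu_\epsilon\ne0,$$
which is recorded in a volume $B$. Here $y_\epsilon=-\rho d$, where $d$ is a random direction and $\rho\to\infty$ as the size $\epsilon$ of the scatterer tends to zero. The correlation $\overline{\tilde v_\epsilon(x)}\tilde v_\epsilon(x')$ of one realization determines $\tilde v_\epsilon$ up to a constant factor.

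To treat finite $\rho$, we assume some compactness. A class $\mathcal A$ of solid obstacles in $B_R$ is *compact* if every sequence in $\mathcal A$ has a subsequence of the form $\Psi_j(D_\infty)$ with $D_\infty\in\mathcal A$. Here the $\Psi_j$ are $C^1$ diffeomorphisms that equal the identity outside $B_R$ and converge to the identity in $C^1$. An example is the class of star-shaped obstacles whose radial functions lie in a closed ball of $C^{1,\alpha}$ and take values in a fixed compact subinterval of $(0,R)$.

**Theorem 6.1 (One realization).** *Let $\mathcal A$ be compact, let $D\in\mathcal A$, and let $B$ be a nonempty bounded open subset of $\{|x|>R\}$. For almost every $d\in\mathbb S^{n-1}$, there is $\rho_0$ such that the following holds for $\rho>\rho_0$. If $D'\in\mathcal A$, $y'\notin\overline{B_R}\cup B$, $\mu,\mu'\in\mathbb C^*$, and*
$$\mu'G_{D'}(\cdot,y')=\mu\,G_D(\cdot,-\rho d)\quad\text{in }B,$$
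*then $D'=D$.*

*Proof.* Take $d\notin P$, with $P$ as in Theorem 5.2 for $\Sigma=\mathbb S^{n-1}$. The identity extends analytically to $\{|x|>R\}\setminus\{y',-\rho d\}$. Comparing singularities gives $y'=-\rho d$ and $\mu'=\mu$.

If the theorem fails, there are points $y_j=-\rho_jd$ with $\rho_j\to\infty$, and obstacles $D_j=\Psi_j(D_\infty)\ne D$, such that
$$v_j=\frac{G_D(\cdot,y_j)}{\phi(0,y_j)}\quad\text{and}\quad v_j'=\frac{G_{D_j}(\cdot,y_j)}{\phi(0,y_j)}$$
agree for $|x|>R$. Their common incident field converges to $e^{ikx\cdot d}$ locally uniformly, together with its derivatives. Hence $v_j\to u(\cdot,d)$ in $H^1_{\rm loc}$, and locally uniformly in $\Omega$.

After pulling back by $\Psi_j$, the sesquilinear form of the problem for $D_j$ converges in norm to that for $D_\infty$. Thus $v_j'\circ\Psi_j$ converges to the plane-wave total field of $D_\infty$. The two limits agree for $|x|>R$, so $D_\infty=D$ by Theorem 5.2. In particular, $|D_j|\to|D|$.

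We finish with the small-measure argument of [26]. Choose $R'>R$ such that $u(x,d)\ne0$ for $|x|\ge R'$. For large $j$, the field $v_j=v_j'$ has no zero in the shell $R'\le|x|<2R'$. Let $V_j$ and $V_j'$ be the components of $\{v_j\ne0\}\cap B_{2R'}$ and $\{v'_j\ne0\}\cap B_{2R'}$ that contain the shell. The two fields agree on the component of $V_j\cap V_j'$ containing the shell, and on its closure. That component is therefore relatively closed in both sets, so $V_j=V_j'$.

By (5.1), the set $\{u(\cdot,d)\ne0\}\cap B_{2R'}$ is connected, and it has full measure in $B_{2R'}\setminus D$. By locally uniform convergence, each of its compact subsets lies in $V_j$ for large $j$. Since $V_j$ is disjoint from $D$ and $D_j$, it follows that
$$|B_{2R'}\setminus(D\cup V_j)|\to0,\qquad|B_{2R'}\setminus(D_j\cup V_j)|\to0 .$$
Any other component $O$ of $\{v_j\ne0\}\cap B_{2R'}$ or $\{v_j'\ne0\}\cap B_{2R'}$ lies in one of these two sets and satisfies $\mathcal H(O)\ne\{0\}$. By Lemma 2.1(c), there is no such component for large $j$. Then $D_j$ and $D$ both have the interior $B_{2R'}\setminus\overline{V_j}$. As they are solid, they coincide, a contradiction. ∎

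## 7. Conclusions

We have shown that Schiffer's problem has an affirmative answer for every sound-soft obstacle, at every wavenumber, for almost every incident direction. The competing obstacle is arbitrary and may depend on the direction. In the asymptotic model of [13], one sufficiently distant random scatterer therefore determines the obstacle within a compact class, even when its position and amplitude are unknown.

The exceptional set depends on $D$ and $k$, and we do not claim that it is empty in general. The proof gives no stability estimate. It also uses the Dirichlet condition in an essential way. For a sound-hard disk, the normal derivative of the total field vanishes on the line through the center in the direction $d$. This line moves with $d$, so the sound-hard case needs a replacement for Theorem 4.3.

## Appendix A. Asymptotics in the complex domain

**Lemma A.1.**

(a) *Let $F$ be a family on $V$. Each point of $V$ is the center of a ball $\mathcal B\subset\mathbb C^n$ such that $F$ extends holomorphically to $\mathcal B\times Q$.*

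(b) *The total field $u$ is a family on $\Omega$. There are $r_0,C>0$ such that, for each $\omega\in\mathbb S^{n-1}$, the function $(r,d)\mapsto u^s(r\omega,d)$ extends holomorphically to $\{\operatorname{Re}r>r_0\}\times Q$ and satisfies*
$$|u^s(r\omega,d)|\le|r|^{-1/2}\,|e^{ikr}|\,e^{C|d|}.\tag{A.1}$$

*Proof.* (a) Let $\chi\in C_c^\infty(V)$ equal one near the given point. Convolve $(\Delta+k^2)(\chi F)$ with $\phi$ and integrate by parts. For $x$ near that point, this gives
$$F(x,d)=\int\big[\phi(x,y)\Delta\chi(y)+2\nabla_y\phi(x,y)\cdot\nabla\chi(y)\big]F(y,d)\,dy.\tag{A.2}$$
For $x$ in a small complex ball and $y\in\operatorname{supp}\nabla\chi$, the number $(x-y)\cdot(x-y)$ has positive real part. The kernel is therefore holomorphic in $x$ there.

(b) The map $d\mapsto e^{ikx\cdot d}$ is holomorphic with values in $H^1(B_R)$, and its norm is at most $e^{C|d|}$. By the well-posedness of (2.1) and interior estimates, $u^s$ is a family on $\Omega$. On each compact subset of $\Omega$, it obeys a bound $|u^s(y,d)|\le e^{C|d|}$.

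Take $\chi$ equal to zero near $D$ and to one outside $B_R$. Since $u^s$ is radiating, (A.2) holds for $F=u^s$ and $|x|>R$. For $x=r\omega$ and $|y|\le R$, the distance $|x-y|$ continues holomorphically to $|r|>4R$ as
$$s=r\big(1-2\omega\cdot y/r+|y|^2/r^2\big)^{1/2},\qquad|s-r|\le C.$$
Moreover, $\phi=\Phi(s)$ and $\nabla_y\phi=\Phi'(s)(y-r\omega)/s$. The large-argument asymptotics of Hankel functions [1, eq. (9.2.3)] give
$$|\Phi(s)|+|\Phi'(s)|\le C|s|^{-(n-1)/2}|e^{iks}|\qquad(\operatorname{Re}s\ge1).$$
Insert these bounds in (A.2) and take $r_0$ large. Constant factors can be absorbed in $e^{C|d|}$ because $|d|\ge1$. ∎

## Appendix B. Common zeros of two holomorphic functions

Let $T\subset\mathbb C$ be a domain, and let $f,g$ be holomorphic on $T\times\mathbb C^*$ and not both identically zero. We recall the structure of the set $\{f=g=0\}$ [8]. It is a locally finite, hence countable, union of isolated points, vertical curves $\{t\}\times\mathbb C^*$, and irreducible curves on which $t$ is not constant.

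Let $W$ be the union of the curves of the last kind. It is closed in $T\times\mathbb C^*$, and its fibers $W_t=\{\zeta:(t,\zeta)\in W\}$ are countable. Through each point $(t_0,\zeta_0)\in W$ passes a branch
$$s\mapsto(t_0+s^\nu,\zeta(s))\in W,\qquad\zeta(0)=\zeta_0,$$
where $\nu\ge1$ is an integer and $\zeta$ is holomorphic near $0$.

The next lemma is a form of a theorem of Julia, Lelong and Tsuji; see [12] for its history. We include a proof for the setting used here.

**Lemma B.1.** *If $W\ne\emptyset$, then $\{t\in T:W_t=\emptyset\}$ is polar. In particular, it meets the real axis in a set of length zero.*

*Proof.* Fix $t_0\in T$, and choose $z_0\notin\{\zeta+\zeta^{-1}:\zeta\in W_{t_0}\}$. The equation $\zeta+\zeta^{-1}=z_0$ has at most two roots, and the closed set $W$ avoids them over some disk $T_0$ about $t_0$. For $t\in T_0$, put
$$h(t)=\sup_{\zeta\in W_t}\big(-\log|\zeta+\zeta^{-1}-z_0|\big).$$
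Then $h(t)=-\infty$ exactly when $W_t$ is empty. The map $\zeta\mapsto\zeta+\zeta^{-1}$ is proper on $\mathbb C^*$, and $W$ is closed. Hence $h$ is upper semicontinuous, $h<+\infty$, and the supremum is attained when $W_t\ne\emptyset$.

Along a branch through a maximizing point, $-\log|\zeta(s)+\zeta(s)^{-1}-z_0|$ is harmonic in $s$. Its mean value property gives the sub-mean inequality for $h$ on small circles. So $h$ is either subharmonic or identically $-\infty$ on $T_0$.

Each point of $T$ therefore has a neighborhood in which the set of empty fibers is either polar or the whole neighborhood. These alternatives define two disjoint open subsets of $T$. Since $T$ is connected and $W\ne\emptyset$, the first alternative holds everywhere. ∎
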